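\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=25truemm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\A{\mathbb{A}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\W{\mathbb{W}}
\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}\def\Hom{\mathrm{Hom}}\def\diag{\mathrm{diag}}
\def\abs{|\cdot|}\def\e{\mathbf{e}}\def\re{\mathrm{Re}\,}\def\Ad{\mathrm{Ad}}
\def\cL{\mathcal{L}}\def\cI{\mathcal{I}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cP{\mathcal{P}}
\def\ol{\overline}\def\St{\mathcal{S}}\def\sH{\mathsf{H}}

\begin{document}
\title{The norms of Miyawaki lifts of integral and half-integral weight, and Atobe's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a refined GGP type formula for the norms of Miyawaki lifts on symplectic and metaplectic groups over a number field. In the Hilbert--Siegel case it holds for every cusp form, tempered or not, and shows that the lift is nonzero if and only if one $L$-value is nonzero. This settles Atobe's nonvanishing conjecture. Its first part is true. Its second part is true for tempered $A$-parameters and false in general.
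\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field and $\sigma$ an irreducible cuspidal representation of $\mathrm{PGL}_2(\A)$. Take $r\in\Z_{>0}$ and $n\in\frac12\Z_{\ge0}$, and put
\[
N=2n+2r,\qquad G=\Sp_{2r},\qquad H=\Sp_{4n+2r}.
\]
If $N$ is odd, we work with genuine representations of the metaplectic covers. Let $\Sigma$ be an Ikeda lift of $\sigma$. By this we mean an irreducible cuspidal representation of $\Sp_{2N}(\A)$ such that
\begin{equation}\label{ps}
\sigma_v=\chi_v\times\chi_v^{-1},\qquad \Sigma_v=\chi_v(\det{}_N)\rtimes1
\end{equation}
for almost all $v$. Let $\pi$ be an irreducible cuspidal representation of $G(\A)$. Its Miyawaki lift is spanned by the functions
\[
\varphi_\psi(h)=\int_{G(F)\backslash G(\A)}\varphi(g,h)\ol{\psi(g)}\,dg\qquad(\varphi\in\Sigma,\ \psi\in\pi,\ h\in H(\A)).
\]

For Siegel modular forms of level one and $n\in\Z$, this lifting is due to Ikeda \cite{Ik}, who conjectured a formula for the norm of $\varphi_\psi$. Ichino \cite{Ic} proved the case $N=2$; see also \cite{X,IKK}. Ito \cite{It} evaluated the local integrals of matrix coefficients that belong to this problem, assuming temperedness at the finite places, and so gave Ikeda's conjecture the shape of a refined Gan--Gross--Prasad formula.

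Atobe \cite{At} studied the lifting for both parities of $N$, using the lifts of Ikeda and Yamana \cite{IY}. We call his setting the \emph{Hilbert--Siegel case}. Here $F$ is totally real and \eqref{ps} holds at every finite place. At each real place, $\sigma_v$ is the discrete series of weight $2k_v$, the representations $\Sigma_v$ and $\pi_v$ have scalar lowest weight $k_v+N/2$, and $\varphi_v,\psi_v$ are lowest weight vectors. (Our $\sigma$ is his $\tau\chi_{-1}^{[N/2]}$.)

\begin{conj}[{\cite[Conjecture 1.6]{At}}]\label{conj}
In the Hilbert--Siegel case, the following hold.
\begin{enumerate}
\item If $n=0$, the Miyawaki lift of $\pi$ is nonzero if and only if $L(1/2,\pi\times\sigma)\ne0$.
\item If $n>0$, the Miyawaki lift of $\pi$ is nonzero.
\end{enumerate}
\end{conj}

For $n=0,\frac12$ and tempered $A$-parameters, Atobe derived this from the global GGP conjecture and a further hypothesis. We prove the following. The $L$-function is the product over all finite places, with the local factors recalled in \S\ref{s:main}.

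\begin{thm}\label{nv}
In the Hilbert--Siegel case, $L(s,\pi\times\sigma)$ is holomorphic at $s=n+\frac12$, and the Miyawaki lift of $\pi$ is nonzero if and only if $L(n+\frac12,\pi\times\sigma)\neq0$. Moreover:
\begin{enumerate}
\item Conjecture \ref{conj}(1) holds for every $\pi$.
\item Conjecture \ref{conj}(2) holds for all $n>0$ if $\pi$ has a tempered $A$-parameter.
\item Conjecture \ref{conj}(2) fails for $F=\Q(\sqrt3)$, $r=2$, $n=\frac12$ and weight $7/2$.
\end{enumerate}
\end{thm}

This follows from our main theorem (Theorem \ref{main}), which is an exact formula for $(\varphi_\psi,\varphi_\psi)$. It extends the formula conjectured by Ito to half-integral weight and to ramified, nontempered local components.

The proof follows a program of Ginzburg and Soudry \cite{GS}, itself modelled on Kudla--Rallis \cite{KR}. For residual kernels on symplectic groups, they conjectured a Siegel--Weil formula and a multiplicativity which together lead to the twisted doubling integrals of \cite{CFGK}. Proposition \ref{sw} and Lemma \ref{mult} are the versions for cuspidal kernels, and the section \eqref{section} is theirs. The passage from a boundary case by constant terms is borrowed from the classical second term identity \cite{GQT}. The link between matrix coefficients of $\Sigma_v$ and twisted doubling was found by Ito for unramified data. Proposition \ref{jac} gives it at all places by another method.

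The plan is as follows. We state the main theorem in \S\ref{s:main} and prove the Siegel--Weil formula in \S\ref{s:sw}. In \S\ref{s:td} we compare twisted doubling integrals with matrix coefficients. The two theorems are proved in \S\ref{s:pf} and \S\ref{s:nv}.

\section*{Notations}

Let $\e$ be the standard character of $\A/F$, and write $[G]=G(F)\backslash G(\A)$. Local measures come from invariant top forms over $\Z$ and the self-dual measure on $F_v$. Their product is the Tamagawa measure, and $(-,-)$ is the $L^2$-inner product. Put $(\Delta_{\Sp_{2d}})_v=\zeta_v(2)\zeta_v(4)\cdots\zeta_v(2d)$.

The symbols $\times$ and $\rtimes$ denote normalized induction. If $N$ is odd, every local or adelic symplectic group stands for its metaplectic cover, and representations of general linear Levi factors are twisted by the genuine Weil character attached to $\e$. The cover splits canonically over rational points, unipotent subgroups, special linear subgroups of Levi factors, and $\Sp(\mathcal O_v)$ for $v\nmid2$. The embeddings of symplectic groups used below lift uniquely.

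We write $e(\rho_v)$ for the largest absolute value of the exponents in the Langlands data of $\rho_v$. Thus $e(\sigma_v)<\frac12$, and $\chi_v(\det_{N+2j})\rtimes1$ is irreducible for finite $v$ and $j\ge 0$ by results of Kudla--Rallis and Sweet (see \cite{IY}). Let $\sigma[d]$ be the Speh representation of $\GL_{2d}(\A)$ \cite{MW2}; we use the same symbol for its Satake parameters. For linear symplectic groups we omit one eigenvalue $1$ from Satake parameters. Put $\cI_d(s)=\sigma[d]\abs^s\rtimes1$, and let $\cE(f)$ be the Eisenstein series of $f\in\cI_d(s)$.

For a symplectic space $V$ we identify $\mathfrak{sp}(V)$ with $\mathrm{Sym}^2V$. If $Y,Y'\subset V$, then $YY'$ denotes the span of products, and also the corresponding group when it is abelian. For isotropic $Y$, let $U_Y$ be the unipotent radical of its stabilizer. A map $\iota\in\Hom(Y,Y^\perp/Y)$ defines a character $\e_\iota(\exp yw)=\e(\langle\iota y,w\rangle)$ of $U_Y$. We put
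\[
\theta_\iota(x)=\int_{[U_Y]}\theta(ux)\ol{\e_\iota(u)}\,du,
\]
and call $\iota$ isotropic if its image is.

We call $(d_1,\dots,d_l)$ an \emph{exponent} of an automorphic form if its constant term to $\GL_2^l\times\Sp$ has a nonzero cuspidal component of type $\sigma\abs^{d_1}\otimes\dots\otimes\sigma\abs^{d_l}\otimes\rho$, logarithms being allowed. No other cuspidal components will occur. A function of uniform moderate growth is determined by its cuspidal components. An automorphic form is square-integrable if $d_1+\dots+d_i<0$ for all exponents and all $1\le i\le l$. See \cite[I.3.4, I.4.11]{MW}; that book includes covering groups.

\section{Statement of the main theorem}\label{s:main}

Let $\varphi=\otimes\varphi_v\in\Sigma$ and $\psi=\otimes\psi_v\in\pi$ be nonzero and $K$-finite. As in \cite{It}, put
\[
\Phi_v(x)=\frac{(\Sigma_v(x)\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)},\quad
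\Psi_v(g)=\frac{(\pi_v(g)\psi_v,\psi_v)}{(\psi_v,\psi_v)},\quad
I(\Phi_v,\Psi_v)=\int_{G(F_v)}\Phi_v(g)\ol{\Psi_v(g)}\,dg.
\]

Consider a finite place $v$ at which \eqref{ps} holds. We call it \emph{principal} if $\chi_v$ is unitary. We call it \emph{unramified} if $\e_v,\chi_v,\varphi_v,\psi_v$ are unramified and, for odd $N$, $v\nmid2$. In both cases let $L(s,\pi_v\times\sigma_v)=L(s,\pi_v\times\chi_v)L(s,\pi_v\times\chi_v^{-1})$, with the standard factors of the doubling method \cite{Ya,Ga}. Put
\[
\cL_v(s)=\frac{(\Delta_{\Sp_{2N}})_v}{(\Delta_G)_v(\Delta_H)_v}\,\frac{L(s+\frac12,\pi_v\times\sigma_v)}{b_v(s)},
\]
where
\[
b_v(s)=\begin{cases}
L(s+r+\frac12,\sigma_v)\prod_{i=1}^rL(2s+2i-1,\sigma_v,\Ad)\,\zeta_v(2s+2i)&N\text{ even},\\[2pt]
\prod_{i=1}^rL(2s+2i,\sigma_v,\Ad)\,\zeta_v(2s+2i-1)&N\text{ odd}.
\end{cases}
\]

At a principal place we normalize the local integral for arbitrary $\pi_v$. Write $\pi_v$ as the Langlands quotient at $\lambda=\lambda^0$ of
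\[
\pi_\lambda=\tau_1\abs^{\lambda_1}\times\dots\times\tau_k\abs^{\lambda_k}\rtimes\pi_0\qquad(\tau_i,\pi_0\text{ tempered}).
\]
Extend $\ol{\Psi_v}$ to a flat family $\ol\Psi_\lambda$ of matrix coefficients of $\pi_\lambda^\vee$. For imaginary $\lambda$, divide $\int\Phi_v\ol\Psi_\lambda$ by the factor $\cL_v(n)$ of $\pi_\lambda$. The quotient extends to an entire function of $\lambda$ (Lemma \ref{loc1}), and $I^\natural(\Phi_v,\Psi_v)$ denotes its value at $\lambda^0$. For tempered $\pi_v$ this is simply $I(\Phi_v,\Psi_v)/\cL_v(n)$.

\begin{thm}\label{main}
Let $S$ and $R$ be disjoint finite sets of places such that all other places are unramified. Assume that every $v\in R$ is principal and that
\begin{equation}\label{C}
e(\pi_v)+e(\sigma_v)<n+\tfrac12\qquad(v\in S).
\end{equation}
Then $I(\Phi_v,\Psi_v)$ converges absolutely for $v\in S$. Let $\cL^S(s)$ be the meromorphic continuation of $\prod_{v\notin S}\cL_v(s)$. If it is holomorphic at $s=n$, then
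\begin{equation}\label{formula}
\frac{(\varphi_\psi,\varphi_\psi)}{(\varphi,\varphi)(\psi,\psi)}
=2^{-c}\,\cL^S(n)\prod_{v\in S}I(\Phi_v,\Psi_v)\prod_{v\in R}I^\natural(\Phi_v,\Psi_v),
\end{equation}
where $c=1$ for $n=0$ and $c=0$ for $n>0$. If it has a pole at $s=n$, the product of the local integrals in \eqref{formula} is zero.
\end{thm}

\begin{rem}
Condition \eqref{C} holds whenever $\pi_v$ is tempered. In the Hilbert--Siegel case $S$ may be the set of real places, so nothing is assumed about $\pi$. For $F=\Q$ and level one, take $S=\{\infty\}$ and $R=\emptyset$; the real computation in \cite{It} then turns \eqref{formula} into Ikeda's formula. We have not removed \eqref{C} at ramified places that are not principal, and we do not treat noncuspidal $\Sigma$.
\end{rem}

From now on $T=S\cup R$, and all automorphic data are fixed by the standard maximal compact subgroups outside $T$.

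\section{A Siegel--Weil formula}\label{s:sw}

\subsection{The tower over $\Sigma$}
Put $z_i=\frac{N-1}2+i$. Let $\rho$ be an irreducible square-integrable representation whose Satake parameter consists of $k$ copies of $\sigma[N]$. By the Gindikin--Karpelevich formula, the intertwining operator $M(z)$ on $\sigma\abs^z\rtimes\rho$ is the product of the local operators at $T$ and
\begin{equation}\label{GK}
\left(\frac{L^T(z-z_1+1,\sigma\times\sigma)}{L^T(z+z_1,\sigma\times\sigma)}\right)^{k}\frac{\beta(z)}{\beta_1(z)}.
\end{equation}
Here $\beta(z)=L^T(z,\sigma)\zeta^T(2z)$ for even $N$, $\beta(z)=L^T(2z,\sigma,\Ad)$ for odd $N$, and $\beta_1$ is obtained by adding $1$ to each argument. A local standard intertwining operator vanishes identically at no point. Hence $M(z)$ has a pole of order at least $k$ at $z_1$.

Let $\Theta_j$ be the space of smooth automorphic forms on $\Sp_{2N+4j}(\A)$ whose only cuspidal component lies in
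\[
\sigma\abs^{-z_j}\times\dots\times\sigma\abs^{-z_1}\rtimes\Sigma .
\]
It is a square-integrable representation of $\Sp_{2N+4j}(F_T)$ of finite length, and $\Theta_0\subset\Sigma$. At $v\notin S$ its elements generate multiples of $\chi_v(\det_{N+2j})\rtimes1$. Indeed, this representation has the required Satake parameter if $v\notin T$, and the required Langlands data if $v\in R$ \cite[Theorem 1.8]{At}. By \cite{MW2}, the normalized constant term of $\Theta_j$ along $U_Y$, $\dim Y=2i$, takes values in
\begin{equation}\label{ct}
\sigma[i]\abs^{-(N+2j-i)/2}\,\hat\otimes\,\Theta_{j-i}.
\end{equation}

\begin{lem}
We have $\Theta_j\neq0$.
\end{lem}
\begin{proof}
Take $\rho=\Sigma$. Poles of $M(z)$ with $z>0$ are simple and give square-integrable residues \cite[IV.3.11]{MW}. Suppose there is one at $z'\ge z_2$, and take $v\notin T$. For $z\ge z'$ the operator $M_v(z)$ is bijective, because its rank one factors are. So $\sigma_v\abs^z\rtimes\Sigma_v$ equals its Langlands quotient, and $M_v(z)$ gives a continuous family of nondegenerate hermitian forms on it. The form is definite at $z'$, hence for all $z\geq z'$. This is impossible, since the matrix coefficients are unbounded for large $z$.

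Now consider the Eisenstein series from $\sigma^{\otimes j}\otimes\Sigma$ at $(z_j,\dots,z_1)$. The rank one operators have simple poles for the simple roots and are regular for the other positive roots. These poles all come from the partial $L$-functions. So the iterated residue is nonzero, and only the longest Weyl element contributes to its constant term.
\end{proof}

\begin{lem}\label{small}
Let $\theta\in\Theta_j$. If $\iota$ is not isotropic, then $\theta_\iota=0$. If it is, then $\theta_\iota$ is left invariant under $U_{\iota(Y)}(\A)\subset\Sp(Y^\perp/Y)(\A)$.
\end{lem}
\begin{proof}
Take $v\notin T$ and realize $\chi_v(\det)\rtimes1$ on the Lagrangian Grassmannian. The $U_Y$-orbit of a Lagrangian is determined by its intersection $Y_1$ with $Y$ and the induced Lagrangian $\bar L$ of $Y^\perp/Y$. It contains $Y_1\oplus\bar L\oplus Y_1^\perp$, with $Y_1^\perp\subset Y^*$, and the stabilizer of this point contains $Y\bar L$. Hence the orbit contributes to the $\e_\iota$-twisted Jacquet module only if $\iota(Y)\subset\bar L$. This proves the first claim.

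The group $U_{\iota(Y)}(F_v)$ fixes each contributing representative and acts trivially on the fibre there. So it acts trivially on the graded pieces of the Jacquet module, filtered by $\dim Y_1$. Being a union of compact groups, it acts trivially on the module. Strong approximation gives the second claim.
\end{proof}

\subsection{The formula}
Let $\W_d$ and $W$ be symplectic spaces of dimensions $4d$ and $2N+4j$, and let $L\subset\W_d$ be a Lagrangian. For $\theta\in\Theta_{j+d}$ and $\varphi'\in\Theta_j$, put
\begin{equation}\label{section}
f(x)=\int_{[\Sp(W)]}\theta^{U_L}(x,y)\ol{\varphi'(y)}\,dy\qquad(x\in\Sp(\W_d)(\A)),
\end{equation}
where the constant term is taken in $\Sp(\W_d\oplus W)$. By \eqref{ct} and a comparison of modulus characters, $f\in\cI_d(\frac{N+2j-d}2)$. For $j=0$ we also put
\[
J(x)=\int_{[\Sp(W)]}\theta(x,y)\ol{\varphi'(y)}\,dy .
\]

Let $Y\subset\W_d$ be isotropic. The integral of $\theta$ over $[U_Y\cap\Sp(\W_d)]$ is $\sum_{\iota:Y\to W}\theta_\iota$. By Lemma \ref{small}, the terms with $\iota\ne0$, grouped by their images, are orthogonal to the cusp form $\varphi'$. Thus \emph{the constant terms of $J$ are obtained by replacing $\theta$ with its constant terms}. In particular, the Siegel constant term of $J$ is $f$.

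\begin{prop}\label{first}
If $j=0$, $d=N$ and the data are $K$-finite, then $M(0)f=f$ and $J=\frac12\cE(f)$.
\end{prop}
\begin{proof}
Put $e_i=i-\frac{N+1}2$ and $\underline e=(e_1,\dots,e_N)$. Note that $e_1+\dots+e_l=l(l-N)/2$. The exponents of $J$ are among the $(e_1,\dots,e_l)$, $0\le l\le N$.

\emph{Step 1: $J$ is automorphic, with Satake parameter $\sigma[N]\oplus\sigma[N]$.}
For $a\le b$, the restriction of $\chi_v(\det_{a+b})\rtimes1$ to $\Sp_{2a}\times\Sp_{2b}$ has the Kudla--Rallis filtration, with pieces induced from
\[
\chi_v\abs^{(b-t)/2}(\det{}_{a-t})\otimes\chi_v\abs^{(a-t)/2}(\det{}_{b-t})\otimes C_c^\infty(\Sp_{2t})\qquad(0\le t\le a).
\]
So the parameters of the two factors of an irreducible unramified subquotient differ by $\sigma[b-a]$, as in \cite{Ik,At}. With $(a,b)=(N,2N)$, this determines the Satake parameters of every $\rho$ in a cuspidal component of $J$, and shows that $J$ is a Hecke eigenfunction.

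A near equivalence class of cuspidal representations has only finitely many infinitesimal characters. For split symplectic and special orthogonal groups this follows from \cite{JS} and the weak transfer of \cite{CFK}, which respects infinitesimal characters. For metaplectic groups, pass to the first occurrence in the split odd orthogonal theta tower. It is cuspidal and of bounded rank, and the theta correspondence matches Satake parameters and infinitesimal characters. Therefore $J$ is a finite sum of eigenfunctions of the centre of the enveloping algebra.

\emph{Step 2: $M(0)f=f$.}
This is a Maass--Selberg relation. Let $P$ be the Siegel parabolic subgroup and $a(x)$ the absolute determinant of the Levi part of $x$. Let $\phi_1$ be the component of $J$ with the infinitesimal character of $\cI_N(0)$, and let $\phi_2=\frac{d}{ds}\cE(fa^s)|_{s=0}$. They have the same real eigenvalue under the Casimir operator at an archimedean place.

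The exponents of $\cE(f)$ and $\phi_2$ are shuffles of $(e_1,\dots,e_l)$ and $(e_1,\dots,e_{N-l})$. The parts of the $P$-constant terms of $\phi_1,\phi_2$ with exponent $\underline e$ are
\[
f_1=f,\qquad f_2=(f-M(0)f)\log a+M'(0)f .
\]
Every other exponent is strictly negative on the closed positive chamber minus the origin, and $\underline e$ vanishes there only on the ray belonging to $P$.

The function $h(x)=\max_\gamma\log a(\gamma x)$, $\gamma\in\Sp_{4N}(F)$, is proper, Lipschitz and right $K$-invariant. Up to a null set, $[\Sp_{4N}]$ is the subset $\mathcal D=\{h=\log a\}$ of $P(F)\backslash\Sp_{4N}(\A)$. Let $\eta$ be a smooth step function falling from $1$ to $0$, and let $\partial$ be the gradient field of $\log a$. Green's formula with the cutoff $\eta(h-t)$ gives
\[
\int_{\mathcal D}\eta'(\log a-t)\,\bigl(\partial\phi_1\cdot\ol{\phi_2}-\phi_1\,\ol{\partial\phi_2}\bigr)=0 .
\]
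Replacing $\phi_i$ by $f_i$ changes the bracket by a function integrable on a Siegel set. Away from a narrow cone around the ray, this follows from the growth estimate \cite[I.4.1]{MW}. In the cone it follows from the same estimate and approximation by the $P$-constant term \cite[I.2]{MW}.

For $f_1,f_2$ the bracket is a nonzero constant times $f\cdot\ol{(f-M(0)f)}$. This is integrable on the level sets of $a$, and $\mathcal D$ exhausts them as $t\to\infty$. Hence $f$ is orthogonal to $f-M(0)f$ in $\cI_N(0)$. Since $M(0)$ is unitary, $M(0)f=f$.

\emph{Step 3: $J=\frac12\cE(f)$.}
By Step 2, the difference does not have the exponent $\underline e$. So it is square-integrable, and all entries of its exponents are at most $\frac{N-3}2$. Suppose it is nonzero. Let $\rho$ be an irreducible summand of the representation that it generates, and let $E(z)$ be an Eisenstein series from $\sigma\abs^z\rtimes\rho$.

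The exponents of $E(z)$ arise by inserting $z$ or $-z$ into an exponent $(d_i)$ of $\rho$. The terms with $z$ involve only intertwining operators on $\GL_4$ at the points $z-d_i$. They are holomorphic at $z_1$, since $z_1-d_i\ge2$. Thus the polar Laurent coefficients of $E(z)$ at $z_1$ have only exponents with $-z_1$ inserted, and are square-integrable.

Choose an unramified Hecke operator whose eigenvalue on $E(z)$ has nonzero derivative at $z_1$. A pole of order at least two would give a nontrivial Jordan block for it on square-integrable automorphic forms, which is impossible. So $E(z)$, and hence $M(z)$, has at most a simple pole at $z_1$. This contradicts \eqref{GK} with $k=2$.
\end{proof}

Put $m=2r=N-2n$. For a function on a symplectic group, let $\flat$ denote the constant term along the parabolic subgroup with Levi factor $\GL_2^{2n}\times\Sp$, followed by restriction to $\Sp$. Put $\Theta=\Theta_N^\flat\subset\Theta_m$. It is nonzero, because unramified Whittaker functions of $\sigma_v$ do not vanish at $1$.

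\begin{prop}\label{sw}
Let $\theta\in\Theta$ and $\varphi'\in\Theta_0$ be $K$-finite. There is a holomorphic family $f_s\in\cI_m(s)$ near $s=n$, with $f_n=f$, such that $\cE(f_s)$ is holomorphic at $n$ and $J=2^{-c}\cE(f_s)|_{s=n}$.
\end{prop}
\begin{proof}
We may assume $n>0$. Write $\theta=\tilde\theta^\flat$, and let $\tilde J,\tilde f$ belong to $\tilde\theta$. Then $J=\tilde J^\flat$ and $f=\tilde f^\flat$. Put $\tilde f_t=\tilde fa^t$.

The constant term of $\tilde J$ has exponent $(e_1,\dots,e_{2n})$ on $\GL_2^{2n}$. In the constant term of $\cE(\tilde f_t)$, exactly two exponents tend to this one as $t\to0$, namely $(e_i+t)_i$ and $(e_i-t)_i$; the other limits contain $e_1$ twice. The first belongs to the identity double coset, which contributes $\cE(\tilde f_t^\flat)$. By the functional equation, the second contributes $\cE((M(t)\tilde f_t)^\flat)$. Therefore $J$ is the constant Laurent coefficient at $t=0$ of $\cE(f_{n+t})$, where
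\[
f_{n+t}=\tfrac12\bigl(\tilde f_t+M(-t)\tilde f_{-t}\bigr)^\flat\in\cI_m(n+t).
\]
We have $f_n=f$ by Proposition \ref{first}.

Since $n>0$, some unramified Hecke operator has an eigenvalue on $\cI_m(s)$ with nonzero derivative at $n$. If $\cE(f_s)$ had a pole, its constant Laurent coefficient would not be an eigenvector. But $J$ is one, as its only cuspidal component is that of $f$.
\end{proof}

\section{Twisted doubling and matrix coefficients}\label{s:td}

\subsection{The zeta integral}
Write $G=\Sp(E)$ and
\[
\W=\W_m=X\oplus E_1\oplus E_2\oplus X^* .
\]
Here $X$ is an isotropic copy of $E$, $E_1$ is $E$ with the form negated, and $E_2=E$. Let $U\subset\Sp(\W)$ be the unipotent radical attached to $X$, let $\iota_1:X\to E_1$ be the identity, and put $\e_U=\e_{\iota_1}$. We identify $G$ with $\Sp(E_2)$. Let $g^\sharp$ denote the action of $g\in G$ on $X,E_1,X^*$ simultaneously.

Let $D\subset E_1\oplus E_2$ be the diagonal and $D'$ a complementary Lagrangian over $\Z$. Take $L=D\oplus X^*$. For $f\in\cI_m(s)$ put
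\[
f^{\rm Sh}(x)=\int_{[XD]}f(ux)\ol{\e_U(u)}\,du .
\]
This applies the Whittaker--Speh--Shalika functional of $\sigma[m]$ to $f$. That functional is nonzero, factorizable and invariant under the diagonal $\GL_m$, and its unramified components do not vanish on spherical vectors (see \cite[\S2.2]{CFGK}, \cite{CFGoK}). Over $\A$, $F_T$ or $F_v$, define
\[
\cF(f)(g)=\int_{XD'}\int_{XX}f^{\rm Sh}(zbg)\,dz\;\ol{\e_U(b)}\,db,\qquad
Z(f)=\int_G\cF(f)(g)\ol{\Psi(g)}\,dg,
\]
where $\Psi=\prod\Psi_v$. For a smooth automorphic function $\phi$ on $\Sp(\W)$, put
\[
\cP(\phi)=\frac1{(\psi,\psi)}\int_{[G\times G]}\int_{[U]}\phi(ug_1^\sharp g_2)\ol{\e_U(u)}\,\psi(g_1)\ol{\psi(g_2)}\,du\,dg_1\,dg_2 .
\]
The next lemma is \cite[Theorem 1]{CFGK} for linear groups. We include a proof that covers both parities.

\begin{lem}\label{unfold}
For $\re s\gg0$ we have $\cP(\cE(f))=Z(f)$.
\end{lem}
\begin{proof}
A character of the unipotent radical of a flag in $\GL_{2m}$ is given by an endomorphism $\nu$ of degree one of the graded space. The corresponding Fourier coefficient of $\sigma[m]$ vanishes unless $\nu^2=0$. Indeed, at an unramified place $\sigma[m]$ is $\chi_v(\det_m)\times\chi_v^{-1}(\det_m)$, and the orbit of a graded subspace $Y$ contributes only if $\operatorname{im}\nu\subset Y\subset\ker\nu$.

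Split the sum defining $\cE(f)$ into the $U(F)$-orbits of the Lagrangians $X_1\oplus\bar L\oplus X_1^\perp$, with $X_1\subset X$ and $\bar L\subset E_1\oplus E_2$. An orbit can contribute only if $\iota_1(X_1)\subset\bar L$. It then involves the coefficient with $\nu:X_1\to\bar L\to X_1^\perp$ given by $\iota_1$ and its transpose. This composite is injective, so $X_1=0$.

The kernel of $\bar L\to X^*$ is $Y=\bar L\cap E_2$. Expanding along $\Hom(\bar L/Y,Y)$, we see that the coefficient is invariant under that group. So the contribution is invariant under $U_Y(\A)\subset G(\A)$, and the cuspidality of $\psi$ removes the terms with $Y\neq0$. The remaining $\bar L$ form the free $G(F)$-orbit of $D$. Unfolding it, and using the invariance of $f^{\rm Sh}$ under $g^\sharp g$, we obtain $Z(f)$.
\end{proof}

Let $a(g)=(a_1,\dots,a_r)$, with $|a_1|\le\dots\le|a_r|\le1$, be the Cartan component of $g\in G(F_v)$. Put $\delta(g)=\prod|a_i|^{2r+2-2i}$ and $|g|=|a_1\cdots a_r|$.

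\begin{lem}\label{est}
Let $v$ be any place, $\alpha<\frac12-e(\sigma_v)$, $\re s\ge0$ and $f\in\cI_m(s)_v$. Then
\[
\int_{XD'}\Bigl|\int_{XX}f^{\rm Sh}(zbg)\,dz\Bigr|\,db\ll\delta(g)^{1/2}|g|^{\re s+\alpha}.
\]
The majorants are uniform for bounded families of $(s,f)$. The same holds over $F_T$, with the product of the bounds.
\end{lem}
\begin{proof}
We argue at one place; the proof for a finite product is identical. Let $\Xi$ be Harish-Chandra's function on $\GL_m$. We first show that the functions $w$ in the Shalika model of $\sigma[m]_v$ satisfy
\begin{equation}\label{kir}
|w(\diag(x,1))|\ll\Xi(x)|\det x|^\alpha .
\end{equation}
Suppose $x$ is diagonal with $|x_1|\le\dots\le|x_m|\le1$. We have $e(\sigma[m]_v)=\frac{m-1}2+e(\sigma_v)$. So the standard estimate for smooth matrix coefficients (see \cite{Su} for the tempered inducing data) bounds them at $\diag(x,1)$ by
\[
\Xi_{\GL_{2m}}(\diag(x,1))\,|\det x|^{-\frac{m-1}2-e(\sigma_v)}\ll\Xi(x)|\det x|^\alpha .
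\]
Let $B$ be the group of block lower triangular matrices whose first diagonal block is lower triangular and whose second is upper triangular. Its product with the Shalika subgroup is open, and $\Ad(\diag(x,1))^{-1}$ is bounded on its Lie algebra.

At a finite place we may therefore average the Shalika functional over a fixed compact open subgroup of $B$, which makes it smooth. At an archimedean place we use the parametrix argument familiar from \cite{BP}. Write the Dirac measure of $B$ as $\sum\phi_i*D_i$, with $\phi_i\in C_c^l(B)$, $l$ large, and $D_i$ in the enveloping algebra. The $\phi_i$ make the functional as differentiable as needed, and the conjugates of the $D_i$ stay bounded. This gives \eqref{kir} for $\|x\|\le1$.

For other $x$, rescaling costs a fixed power of $\|x\|$. Equivariance under the upper right block removes this power: it gives bounded support, or multiplication by arbitrary polynomials in $x$.

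Now choose bases of $X$ and $D$ that are dual for $\langle\iota_1\cdot,\cdot\rangle$, and put $A(x)=\int_{XX}f^{\rm Sh}(zx)\,dz$ and $s_0=\re s$. For a matrix $y$ with singular values $y_i$, put $\sH(y)=\prod\max(1,|y_i|)$. Apply the Iwasawa decomposition to $z$, and use \eqref{kir} and $\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y)$. For $p\in\GL(X)$, $x\in\GL(D)$, $u\in U_D$ and $k\in K$ we get
\[
|A(u(p,x)k)|\ll|\det x|^{s_0+m+\frac12+\alpha}\,|\det p|^{\frac12+\alpha-s_0}\,\Xi({}^tp\,x).
\]
The $z$-integral converges because $\int_{\mathrm{Sym}_m}\sH(z)^{-\kappa}dz<\infty$ for $\kappa=s_0+m+\frac12-\alpha>m$.

In $\Sp(D\oplus D')$, the $\GL(D)$-component $t$ of $g$ has singular values comparable to $(a_1,\dots,a_r,1,\dots,1)$. Regard $b$ as an element of $\Hom(D,X)$ and put $y=bt$. Write
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}=\begin{pmatrix}p&0\\ *&q\end{pmatrix}k,\qquad|\det p|=|\det q|^{-1}=\sH(y).
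\]
Then
\begin{equation}\label{maj}
|A(bg)|\,db\ll|\det t|^{s_0+\frac12+\alpha}\,\sH(y)^{-m-2s_0}\,\Xi({}^tp\,t\,q)\,dy .
\end{equation}
The function $A$ is equivariant under $\mathrm{Sym}^2(X\oplus D)$. As above, this allows us to insert any positive power of $\omega=(1+\|{}^tt(b+{}^tb)t\|)^{-1}$ in \eqref{maj}. For $\epsilon>0$ and a large fixed $l$ we have
\[
\int\sH(y)^{-m-\epsilon}\,\Xi({}^tp\,t\,q)\,dy\ll\Xi(t),\qquad
\int\sH(y)^{-m+\frac12}\,\omega^l\,dy\ll|\det t|^{-C}.
\]
For the first bound, average over $y\mapsto k_1yk_2$; what remains is a convergent intertwining integral with tempered data. For the second, return to the variable $b$ and split it into symmetric and skew parts; the integral of $\sH^{-\kappa}$ over skew matrices converges for $\kappa>m-1$.

H\"older's inequality with weights $1-\eta$ and $\eta$, where $(1-\eta)\epsilon=\eta/2$, now gives
\[
\int|A(bg)|\,db\ll|\det t|^{s_0+\frac12+\alpha-C\eta}\,\Xi(t)^{1-\eta}.
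\]
Finally, $\Xi(t)|\det t|^{1/2}$ is $\delta(g)^{1/2}$ up to logarithms. Start with a slightly larger $\alpha$ and take $\eta$ small.
\end{proof}

Since $|\Psi_v(g)|\ll\delta(g)^{1/2}|g|^{-e(\pi_v)-\epsilon}$, condition \eqref{C} implies that $Z_S(f)$ converges for $\re s\ge n$. It is continuous in $(s,f)$ there, and holomorphic for $\re s>n$.

\subsection{The Fourier coefficients of the section}
Fix $j\ge0$ and write $W=E\oplus E'$, of dimension $2N+4j$. Put $H'=\Sp(E')$. Let $\St\simeq H'\backslash\Sp(W)$ be the variety of symplectic embeddings $\xi=y^{-1}\xi_0:E\to W$, where $\xi_0$ is the inclusion.

Write $\iota_1=\iota_0+\kappa_0$ with $\iota_0:X\to D'$ and $\kappa_0:X\to D$. Let $\mathcal Q$ be the variety of isotropic maps
\[
\iota=\iota_0+\kappa+\xi:X\longrightarrow D'\oplus D\oplus W .
\]
Its fibre over $\kappa=\kappa_0$ is $\St$. The group $U'=U_D\subset\Sp(D'\oplus D\oplus W)$ acts simply transitively on $\mathcal Q$ over $\Z$. Define $u_\iota\in U'$ by $u_\iota\iota=\iota_0$, and put $u_0=u_{\iota_1+\xi_0}$.

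For $\theta\in\Theta_{j+m}$, let $\Lambda_\theta(x)$ be the function $y\mapsto\theta_{\iota_0}(yx)$ on $\Sp(W)(\A)$. By Lemma \ref{small} it is the Shalika coefficient of the constant term along $U_{X\oplus D'}$. So, by \eqref{ct}, $\theta\mapsto\Lambda_\theta(u_0)$ is a continuous map to $\Theta_j$ that is nonzero on every nonzero subrepresentation.

Let $\varrho$ denote right translation, and let $g_W$ be $g\in G$ acting on $E\subset W$. For $\iota=\iota_1+\xi_0$, the element $u_0$ induces the obvious isomorphism from $\iota(X)^\perp/\iota(X)=E_2\oplus E'$ to $W$. Hence
\begin{equation}\label{equi}
\Lambda_\theta(u_0ghx)=\varrho(g_Wh)\Lambda_\theta(u_0x),\qquad\Lambda_\theta(u_0g^\sharp g_Wx)=\Lambda_\theta(u_0x)\qquad(g\in G,\ h\in H').
\end{equation}

\begin{prop}\label{jac}
Let $f\in\cI_m(n+j)$ be the section \eqref{section}. For $g\in G(F_T)$ we have
\[
\cF_T(f)(g)=\int_{\St(F_T)}\bigl(\varrho(g_W)\Lambda_\theta(u_0y),\varrho(y)\varphi'\bigr)\,dy .
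\]
\end{prop}
\begin{proof}
Let $\iota':D\to X^*$ be the map with $\e_{\iota'}=\e_U$ on $XD$. Define $\Lambda'_\theta$ from $\theta_{\iota'}$ as above. Then $f^{\rm Sh}(x)=(\Lambda'_\theta(x),\varphi')$ by Lemma \ref{small}.

Integrate $\theta$ over $[XX\cdot XD\cdot U']$ against the character that is $\ol{\e_U}$ on $XD$ and trivial on the other two factors. Expand the inner integral over $[XX\cdot XD]$ along $U_X$. By Lemma \ref{small} this gives $\sum_{\iota\in\mathcal Q(F)}\theta_\iota$, a sum over one free $U'(F)$-orbit. Alternatively, expand the inner integral over $[XD\cdot U']$ along $U_D$. This gives the sum over the isotropic maps congruent to $\iota'$ modulo $X$, which form one free $XX(F)$-orbit. Both Fourier series converge absolutely, and unfolding yields
\begin{equation}\label{exch}
\int_{XX(\A)}\Lambda'_\theta(zx)\,dz=\int_{\mathcal Q(\A)}\Lambda_\theta(u_\iota x)\,d\iota .
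\end{equation}

Let $x$ have components only in $T$. We have
\begin{equation}\label{char}
\Lambda_\theta(u_\iota ux)=\e_\iota(u)\Lambda_\theta(u_\iota x)\qquad(u\in U_X).
\end{equation}
So outside $T$ the right integrand in \eqref{exch} is supported on integral points, where it is constant. On $\mathcal Q(F_T)$ it is a $\Theta_j$-valued function of rapid decay, by \eqref{char} and uniform moderate growth. The same applies to the left integrand. Thus \eqref{exch} holds over $F_T$, and
\[
\cF_T(f)(g)=\int_{XD'}\int_{\mathcal Q}\e_{\kappa-\kappa_0}(b)\,(\Lambda_\theta(u_\iota g),\varphi')\,d\iota\,db .
\]
The inner integral is integrable in $b$ by Lemma \ref{est}.

The map $\iota\mapsto\kappa$ is a base change of $\xi\mapsto\xi^*\langle\,,\rangle$, so it is smooth over $\Z$ along $\St$. The induced top form on $\St$ is thus an invariant generator over $\Z$, and gives the quotient measure. Nearby fibres are carried to $\St$ by elements of $\GL(E)$ close to $1$, so the fibre integral is continuous at $\kappa_0$. Fourier inversion gives
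\[
\cF_T(f)(g)=\int_{\St(F_T)}(\Lambda_\theta(u_{\iota_1+\xi}\,g),\varphi')\,d\xi .
\]
It remains to use $u_{\iota_1+y^{-1}\xi_0}=y^{-1}u_0y$ and \eqref{equi}.
\end{proof}

For $v\notin T$ put
\[
\mu_v(s)=\prod_{i=1}^r\zeta_v(4s+2r+2i)^{-1},\qquad\text{so that}\qquad\operatorname{vol}\St(\mathcal O_v)=\mu_v(n+j).
\]

\begin{lem}\label{mult}
For $j=0$ we have
\[
\cP(J)=\frac{\mu^T(n)}{(\psi,\psi)}\int_{\St(F_T)}\bigl(\Lambda_\theta(u_0y)_\psi,(\varrho(y)\varphi')_\psi\bigr)\,dy .
\]
\end{lem}
\begin{proof}
By Lemma \ref{small}, the $(U,\e_U)$-coefficient of $\theta$ is $\sum_{\xi\in\St(F)}\theta_{\iota_1+\xi}$. Unfold this sum against the cusp form $\varphi'$, replace $y$ by $(g_1)_Wy$, and apply \eqref{equi}. The $(U,\e_U)$-coefficient of $J$ at $g_1^\sharp g_2$ becomes
\[
\int_{\St(\A)}\int_{[H]}\Lambda_\theta(u_0y)(g_2,h)\,\ol{\varphi'((g_1,h)y)}\,dh\,dy .
\]
Outside $T$ the integrand is supported on $\St(\mathcal O_v)$, which is a single $\Sp(W)(\mathcal O_v)$-orbit. Now integrate against $\psi(g_1)\ol{\psi(g_2)}$.
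\end{proof}

The objects $f$ and $J$, and the tensor $\Lambda_\theta(u_0y)\otimes\ol{\varrho(y)\varphi'}$, depend continuously on $\omega=\theta\otimes\ol{\varphi'}$. So they extend to completed tensor products, as do the last two results. We write them as $f_\omega$, $J_\omega$ and $\Lambda_\omega(y)$. The next lemma removes the integral over $\St$.

\begin{lem}\label{delta}
Let $\Theta'\subset\Theta_{j+m}$ be a closed subrepresentation, $\theta\in\Theta'$ and $\varphi'\in\Theta_j$. There is $\omega\in\Theta'\,\hat\otimes\,\ol{\Theta_j}$ such that
\[
\int_{\St(F_T)}\mathcal B(\Lambda_\omega(y))\,dy=\mathcal B(\Lambda_\theta(u_0)\otimes\ol{\varphi'})
\]
for every continuous $H'(F_T)$-invariant functional $\mathcal B$ on $\Theta_j\,\hat\otimes\,\ol{\Theta_j}$.
\end{lem}
\begin{proof}
By the Dixmier--Malliavin theorem for the diagonal action of $\Sp(W)(F_T)$, write $\theta\otimes\ol{\varphi'}=\sum_i\int\phi_i(y)\,y\omega_i\,dy$ with $\phi_i\in C_c^\infty$. Let $\eta_i\in C_c^\infty(\St(F_T))$ be the integral of $\phi_i$ along $H'(F_T)$. The right side is then $\sum_i\int\eta_i(y)\mathcal B(\Lambda_{\omega_i}(y))\,dy$.

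Extend $\eta_i$ to a test function on $\Hom(X,W)(F_T)$, and write $\eta_i(\xi)=\int_{XW}\hat\eta_i(z)\e_\xi(\exp z)\,dz$. Put $\omega=\sum_i\int\hat\eta_i(z)(\exp z\otimes1)\omega_i\,dz$. Then $\Lambda_\omega=\sum\eta_i\Lambda_{\omega_i}$ by \eqref{char}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:pf}

\subsection{Finite places}
Fix $v\notin S$ and drop it from the notation where possible. Let $\Phi(x)=\langle x\phi,\phi^\vee\rangle$ be a matrix coefficient of $\chi(\det_{N+2j})\rtimes1$. Write $E'=E^-\oplus E''$, with $E^-$ a negated copy of $E$. Induce from the sum of the diagonal of $E\oplus E^-$ and a Lagrangian of $E''$.

The orbit of this Lagrangian under $G\times K_{H'}$ is open and dense, and its stabilizer is compact. So, up to a positive constant,
\[
\Phi(g)=\int_{K_{H'}}\int_G\phi_k(xg)\phi^\vee_k(x)\,dx\,dk\qquad(g\in G).
\]
Here $\phi_k$ is the restriction of $k\phi$ to $\Sp(E\oplus E^-)$. It is a section of $\chi\abs^{n+j}(\det_m)\rtimes1$, and every section arises in this way. Let $Z_1(\phi_k)=\int_G\phi_k(x)\,x\,dx$ be the operator of the classical doubling method. For $\ol\Psi(g)=\langle gw,w^\vee\rangle$ we obtain
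\begin{equation}\label{two}
\int_G\Phi\,\ol\Psi=\int_{K_{H'}}\bigl\langle Z_1(\phi_k)w,\,Z_1(\phi_k^\vee)w^\vee\bigr\rangle\,dk .
\end{equation}
This converges absolutely if $j$ is large, or if $\chi$ is unitary and $\Psi$ is tempered.

\begin{lem}\label{unr}
Let $v\notin T$, and let $f^0_s$ be the spherical section with $(f_s^0)^{\rm Sh}(1)=1$. Then $Z_v(f_s^0)=\mu_v(n)\cL_v(s)$ for $\re s\gg0$.
\end{lem}
\begin{proof}
By Lemma \ref{delta}, there are data for which the two sides of Proposition \ref{jac} are nonzero. Compare that proposition for $T$ and for $T\cup\{v\}$. This gives $\cF_v(f^0_{n+j})=\mu_v(n+j)\,\Phi|_G$, where $\Phi$ is the spherical function.

Put $s=n+j$, with $j$ large, and give $G(\mathcal O)$ volume one for the moment. By \cite{PSR,Ga}, the unramified doubling integral is $L(s+\frac12,\pi\times\chi)$ divided by
\[
L(s+r+\tfrac12,\chi)\prod_{i=1}^rL(2s+2i-1,\chi^2)\quad(N\text{ even}),\qquad\prod_{i=1}^rL(2s+2i,\chi^2)\quad(N\text{ odd}).
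\]
To normalize $\Phi(1)=1$, we divide \eqref{two} by $\int_G|x|^{N+2j+1}dx$. This is a doubling integral for the trivial representation of the linear group, and equals $\mu_v(s)\prod_{i=1}^{2r}\zeta_v(2s+i)$. Returning to our measure, we get
\[
Z_v(f^0_s)=(\Delta_G)_v^{-1}\,L(s+\tfrac12,\pi\times\sigma)/b_v(s)=\mu_v(n)\cL_v(s).
\]
Both sides are power series in $q_v^{-s}$ that converge near $0$; for the left side, see the Iwasawa decompositions in Lemma \ref{est}. They agree for all large $j$, so they are equal.
\end{proof}

Now let $v\in R$. We use the following result of Yamana \cite{Ya}, valid for symplectic and metaplectic groups. For irreducible $\pi$ and $\re s>-\frac12$, the operators $Z_1^\natural=Z_1/L(s+\frac12,\pi\times\chi)$ are holomorphic on holomorphic sections, and at each point they are not all zero. The $L$-factor is multiplicative in the Langlands data.

\begin{lem}\label{loc1}
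For every $j\geq0$, the function $\int\Phi\,\ol\Psi_\lambda\big/L(n+j+\frac12,\pi_\lambda\times\sigma)$ extends to an entire function of $\lambda$. For suitable $\varphi_v,\psi_v$ we have $I^\natural(\Phi_v,\Psi_v)\neq0$.
\end{lem}
\begin{proof}
On the family $\pi_\lambda$, the operator $Z_1^\natural$ is rational in $(q^{-s},q^{-\lambda})$. It has no pole with $\re s>-\frac12$ for generic $\lambda$, since $\pi_\lambda$ is then irreducible. It is regular near any given $\lambda$ if $\re s$ is large. So no polar divisor meets $\re s>-\frac12$, and the first claim follows from \eqref{two}.

At $\lambda^0$ these operators induce those of $\pi_v$ and $\pi_v^\vee$, by continuation in $s$. As $\pi_v$ is unitary, $I^\natural(\Phi_v,\Psi_v)$ is a nonzero multiple of
\[
\int_{K_H}\bigl\|Z_1^\natural((\varphi_v)_k)\,\ol{\psi_v}\bigr\|^2\,dk .
\]
This is positive for suitable vectors.
\end{proof}

\begin{lem}\label{loc2}
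Let $f_s$ be a standard section of $\cI_m(s)_v$. Then
\[
\int_G\cF(f_s)\,\ol\Psi_\lambda\Big/L(s+\tfrac12,\pi_\lambda\times\sigma)
\]
is a rational function of $(q^{-s},q^{-\lambda})$, regular at every point $(n,\lambda)$.
\end{lem}
\begin{proof}
The Shalika functional of $\chi(\det_m)\times\chi^{-1}(\det_m)$ is a Jacquet integral over $XD$, which is entire in the inducing characters. So the numerator is the value at $t=0$ of
\[
\int_G\int_U\phi(ug)\ol{\e_U(u)}\,\ol\Psi_\lambda(g)\,du\,dg,\qquad
\phi\in\chi\abs^{s+t}(\det{}_m)\times\chi^{-1}\abs^{s-t}(\det{}_m)\rtimes1,
\]
where the induction is from the flag $X^*\subset L$. The integral converges absolutely for $\re s\gg\re t\gg0$. For large $\re s$ it continues to $t=0$, by the bounds \eqref{kir} and \eqref{maj} with a smaller $\alpha$.

Conjugate $u$ by a small compact open subgroup of $\GL(X)$ and average. This leaves $\phi(ug)$ unchanged and confines the $XE_1$-coordinate of $u$ to a fixed lattice. The integral becomes
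\[
\int_{U_2}\int_G\phi'(gu)\,\ol\Psi_\lambda(g)\,dg\,du,\qquad U_2=U\cap\Sp(X\oplus E_2\oplus X^*),
\]
where $\phi'$ is a finite combination of translates of $\phi$. The inner integral is a classical doubling integral. It produces a section of $\chi\abs^{s+t+r}(\det_m)\rtimes\pi_\lambda$, to which the outer integral applies the standard intertwining operator. Both operations are rational in the parameters, which proves rationality.

For large $j$, the representation $\cI_m(n+j)_v$ is irreducible, because its intertwining operator is bijective and has the Langlands quotient as image. Hence the sections $f_\omega$ of level $j$ form a space $\cI_m(n+j)_v\otimes\mathcal R$, and $\cF_{T\setminus\{v\}}$ is nonzero on $\mathcal R$ by Lemma \ref{delta}. By Proposition \ref{jac}, $\cF_v(f_{n+j})$ is then a finite sum of restrictions of matrix coefficients of $\chi(\det_{N+2j})\rtimes1$. So by Lemma \ref{loc1}, our rational function is entire in $\lambda$ on the fibre $s=n+j$, for all large $j$.

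A polar divisor that dominates the $q^{-s}$-line would give a pole on all but finitely many fibres. Thus every polar divisor is a fibre. The fibre $s=n$ is not polar, since for imaginary $\lambda$ the function stays bounded as $s$ decreases to $n$, by Lemma \ref{est}.
\end{proof}

\subsection{Conclusion}
Put $Z_T^\natural(f_s)=Z_T(f_s)/\prod_{v\in R}\cL_v(s)$. By Lemmas \ref{unfold} and \ref{unr} and meromorphic continuation,
\[
\cP(\cE(f_s))=\mu^T(n)\,\cL^S(s)\,Z_T^\natural(f_s)\qquad(\re s>n).
\]
By Lemmas \ref{est} and \ref{loc2}, $Z^\natural_T(f_s)$ tends to a limit $Z_T^\natural(f_n)$ as $s$ decreases to $n$, and the limit depends continuously on $f_n$ alone. Apply this to the family of Proposition \ref{sw}. If $\cL^S$ is holomorphic at $n$, then
\begin{equation}\label{last}
\cP(J_\omega)=2^{-c}\mu^T(n)\,\cL^S(n)\,Z_T^\natural(f_\omega).
\end{equation}
If it has a pole, then $Z_T^\natural(f_\omega)=0$. These statements hold for $K$-finite $\omega$, and hence for all $\omega\in\Theta\,\hat\otimes\,\ol{\Theta_0}$ by continuity.

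As $\Theta_0$ is irreducible, there is $\theta\in\Theta$ with $\Lambda_\theta(u_0)=\varphi$. Take $\varphi'=\varphi$ and choose $\omega$ by Lemma \ref{delta}. Lemma \ref{mult} and Proposition \ref{jac} give
\[
\cP(J_\omega)=\mu^T(n)\frac{(\varphi_\psi,\varphi_\psi)}{(\psi,\psi)},\qquad
\cF_T(f_\omega)(g)=(\varphi,\varphi)\prod_{v\in T}\Phi_v(g_v).
\]
The second identity and Lemma \ref{est} show that $I(\Phi_v,\Psi_v)$ converges absolutely for $v\in S$. Integrate that identity, using imaginary $\lambda$ at the places of $R$, and continue to $\lambda^0$ by Lemma \ref{loc2}. The result is
\[
Z_T^\natural(f_\omega)=(\varphi,\varphi)\prod_{v\in S}I(\Phi_v,\Psi_v)\prod_{v\in R}I^\natural(\Phi_v,\Psi_v).
\]
Together with \eqref{last}, this proves Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{nv}}\label{s:nv}

\subsection{The criterion}
All finite places are principal, by the Ramanujan bound for $\sigma$ \cite{Bl}. Let $S$ be the set of real places. There $\pi_v$ is a discrete series, since $k_v+N/2>r$, so \eqref{C} holds. As Ito observed, the lowest weight vector of $\Sigma_v$ generates $\pi_v$ under $G(F_v)$. Hence $I(\Phi_v,\Psi_v)=\int|\Psi_v|^2>0$.

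By Lemma \ref{loc1}, the product of the local integrals in \eqref{formula} is nonzero for suitable vectors. So $\cL^S$ is holomorphic at $n$, and \eqref{formula} holds for all factorizable vectors. The product of the $b_v(s)$ is finite and nonzero at $s=n$. This proves the criterion and assertion (1).

If $\pi$ has a tempered $A$-parameter, its partial $L$-function twisted by $\sigma$ is a product of Rankin--Selberg $L$-functions of unitary cuspidal representations. These have no zero with $\re s\ge1$ \cite{JS,Sh}, and local factors have no zeros. This proves (2).

\subsection{A counterexample}
Let $F=\Q(\sqrt3)$ and $F'=F(\sqrt{-1})$. This CM extension is unramified at all finite places. Let $\varepsilon_{F'/F}$ be its quadratic character. The product of the groups $F_v'^\times/F_v^\times$ over the nonsplit places is compact and embeds in $\A_{F'}^\times/F'^\times\A^\times$. So among the unitary Hecke characters of $F'$ with a given restriction to $\A^\times$, we may prescribe the components at all nonsplit places. Choose $\mu$ and $\nu$ as follows.
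\begin{itemize}
\item $\mu|_{\A^\times}=\varepsilon_{F'/F}$, the character $\mu$ is unramified at the inert places, and $\mu_v=(z/|z|)^{\pm1}$ at infinity.
\item $\nu|_{\A^\times}=1$ and $\nu_v=\mu_v^4$ at infinity. The character $\nu$ has conductor exponent one at one inert place and is unramified at the other inert places.
\end{itemize}

Compute root numbers with an additive character of $\A_{F'}/(F'+\A)$. For a character that restricts to $\varepsilon_{F'/F}$, the local sign is $1$ at a split place. At an inert place it is a fixed sign times $(-1)^a$, where $a$ is the conductor exponent. At an infinite place, for $(z/|z|)^l$, it is a fixed sign times the sign of $l$; see \cite[\S\S2--3]{GGP}. We may therefore choose the signs at infinity so that $\epsilon(\frac12,\mu)=1$. Then $\epsilon(\frac12,\mu\nu)=-1$, and so $L(\frac12,\mu\nu)=0$.

Let $\sigma$ and $\rho$ be the automorphic inductions of $\mu$ and $\nu$. The representation $\sigma$ has trivial central character, parallel weight $2$ and root number $1$, and it is a principal series at every finite place. So it has an Ikeda--Yamana lift $\Sigma$ of degree $N=5$ and weight $7/2$ \cite{IY}, \cite[\S1]{At}.

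The representation $\rho$ is cuspidal and orthogonal, so $\rho\boxtimes S_2$ is an $A$-parameter of Soudry type for $\mathrm{Mp}_4$. We use its description by Gan and Ichino \cite{GI}. At each finite place, the member of the packet attached to the trivial character is the Langlands quotient of $\rho_v\abs^{1/2}\rtimes1$. At each real place, the member attached to the sign $-1$ contains the holomorphic discrete series with infinitesimal character $(\frac52,\frac32)$, which has scalar weight $7/2$. A tensor product of members occurs in the discrete spectrum when the product of the signs is $1$.

There are two real places, so these components give a discrete automorphic representation $\pi$. It is cuspidal, because its archimedean component is tempered. We have
\[
L(s,\pi\times\sigma)=\prod_\pm L(s\pm\tfrac12,\mu\nu)\,L(s\pm\tfrac12,\mu^{-1}\nu).
\]
All four factors are entire, so $L(1,\pi\times\sigma)=0$. By the criterion, the Miyawaki lift of $\pi$ from degree $2$ to degree $3$ is zero. This proves (3).\qed

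\end{document}
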